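# Differentially private multivariate medians in polynomial time: a threshold at $d^{4/3}$ samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** The error of a multivariate median is naturally measured relative to the unknown shape of the data. Under pure differential privacy, the halfspace median attains small Mahalanobis error from about $d$ Gaussian observations, but it takes exponential time. The best polynomial-time bound we know of needs about $d^2$ observations. We show that the polynomial-time threshold is $d^{4/3}$. We construct a depth function, computable by semidefinite programming, whose exponential mechanism attains Mahalanobis error $\alpha$ from $\widetilde O(d^{4/3}\epsilon^{-2/3}+d/(\alpha^2\epsilon))$ observations. We then prove that a polynomial improvement of the first term, even at constant accuracy and constant success probability, would detect sparse vectors in random subspaces below the conjectured computational threshold. Subject to that conjecture, efficient pure privacy costs a factor $d^{1/3}$ that neither inefficient pure privacy nor efficient approximate privacy pays.

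## 1. Introduction

Depth functions are a natural source of private location estimators, because one observation changes a depth value very little. Ramsay, Jagannath and Chenouri (2022) developed this idea into a finite-sample theory of multivariate medians under pure differential privacy. Their main example is the halfspace median of a Gaussian sample. They bound its Euclidean error, note that it takes exponential time to compute, and raise the question of a bound in Mahalanobis distance.

When time is unlimited, about $d$ observations suffice for such a bound (Example 1 below; see also Liu et al., 2021, and Brown et al., 2021). Under approximate differential privacy, Brown, Hopkins and Smith (2023) and Kuditipudi, Duchi and Haque (2023) attain nearly linear sample size in polynomial time. Under pure privacy, efficient estimators with nearly linear sample size measure error in a known metric (Hopkins, Kamath and Majid, 2022; Hopkins et al., 2023). The recent estimator of Ramsay (2026) also takes the covariance as given. For an unknown covariance, the best efficient bound we know of comes from first learning the covariance privately, which takes $\widetilde O(d^2)$ observations (Hopkins et al., 2023).

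Known computational barriers do not settle the matter. Georgiev and Hopkins (2022) showed that a private estimator with a very small failure probability is robust, and so inherits computational lower bounds for robust estimation. That argument gives no barrier here for an estimator that only has to succeed with probability $2/3$.

We determine the polynomial-time sample complexity of this problem. Two earlier works are technically closest. Hopkins et al. (2023) obtain private estimators from semidefinite relaxations of the distance to a well-behaved dataset, and we follow their use of convex level sets and volume computation. Diakonikolas et al. (2025) certify sparse singular values of Gaussian matrices through Schatten norms and apply this to robust estimation in Mahalanobis distance. Section 3 uses their idea, with a self-contained proof of the case that we need.

### 1.1 Our contributions

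- We introduce a depth function with convex contours and sensitivity $1/n$ that can be evaluated in polynomial time. Its private median needs $\widetilde O(d^{4/3})$ Gaussian observations for fixed $\epsilon$ and accuracy, and it tolerates adversarial outliers (Theorem 1).
- We prove that every purely private estimator with constant Mahalanobis error and constant success probability yields a test for sparse vectors in random subspaces (Theorem 3). The reduction makes only $O(\log d)$ calls to the estimator.
- Under the usual hardness conjecture for that test, the two bounds match in both $d$ and $\epsilon$ at constant accuracy (Corollary 4). We also prove low-degree evidence for the precise conjecture used (Proposition 10).

## 2. Main results

Write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|x\|_\Sigma=|\Sigma^{-1/2}x|$. For $R\ge1$, let $\mathcal G_d(R)$ be the set of laws $\mathcal N(\theta,\Sigma)$ on $\mathbb R^d$ with
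$$|\theta|\le R,\qquad R^{-2}I\preceq\Sigma\preceq R^2I .$$
Some bound of this kind is necessary under pure privacy. Our dependence on $R$ is logarithmic. The letter $C$ denotes universal constants.

### 2.1 Differential privacy

Two datasets of size $n$ are adjacent if they differ in at most one point. An estimator is $\epsilon$-differentially private if passing to an adjacent dataset multiplies the probability of any event by at most $e^\epsilon$. Changing $\kappa$ points then multiplies it by at most $e^{\epsilon\kappa}$.

If a function $h(y;X)$ changes by at most one between adjacent datasets, then sampling from the density proportional to $e^{-\beta h(y;X)}$ on a fixed cube is $2\beta$-differentially private. This is the exponential mechanism of McSherry and Talwar (2007).

### 2.2 A depth function computable in polynomial time

We call a point deep if it is the mean of a second-moment matrix that dominates nearly all of the data and is still supported by the data after any small set of points is deleted. We cannot examine every small set, so we use a relaxation.

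Let $b=(b_1,\dots,b_n)$ and $u\in\mathbb R^{d+1}$ be indeterminates, and put $s=\sum_i b_i$. Consider quadratic forms in $u$ whose coefficients are polynomials of degree at most $8$ in $b$, taken modulo $b_i^2=b_i$. A *pseudo-expectation of level $t$* is a linear functional $\tilde{\mathbb E}$ on this space such that $\tilde{\mathbb E}|u|^2=1$ and, for every linear form $q$ in $u$,
$$\tilde{\mathbb E}\,q^2\ge0\quad\text{if }\deg_b q\le4,\qquad\qquad \tilde{\mathbb E}\,(t-s)q^2\ge0\quad\text{if }\deg_b q\le3 .$$
Evaluation at a unit vector $u$ and a $0/1$ vector $b$ with at most $t$ ones is an example.

Fix an integer $r$. For a dataset $X=(x_1,\dots,x_n)$, put $\tilde x_i=(x_i,1)$ and $S_w=\sum_i w_i\tilde x_i\tilde x_i^\top$. Let $e$ be the last basis vector of $\mathbb R^{d+1}$. For integers $0\le k\le r$, define
$$V_k(w,S)=\max_{\tilde{\mathbb E}\text{ of level }r-k}\tilde{\mathbb E}\Big[\tfrac12u^\top Su-\sum_i(1-b_i)w_i(u\cdot\tilde x_i)^2\Big],$$
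$$f_k(y;X)=\min\Big\{|Se-n(y,1)|\vee V_k(w,S)\ :\ w\in[0,1]^n,\ \sum_i(1-w_i)\le k,\ S\succeq S_w\Big\}.$$
Taking $b=0$ shows that
$$S\preceq 2S_w+2V_k(w,S)\,I, \tag{2.1}$$
so the minimum is attained.

Let $K=\lfloor r/2\rfloor$ and $\tau=1/(8rR^4)$. The *outlyingness* $\mathrm{Out}(y;X)$ is the least $k\in\{1,\dots,K-1\}$ with $f_k(y;X)\le k\tau$, or $K$ if there is none. The depth of $y$ is $(K-\mathrm{Out}(y;X))/n$. With $\tau=0$ this depth is affine invariant. The positive tolerance is there for computation.

Our estimator $\tilde\theta_n$ is a discretized draw from
$$\pi_X(dy)\propto\exp\big(-\epsilon\,\mathrm{Out}(y;X)/6\big)\,dy\qquad\text{on } Q=[-2R,2R]^d. \tag{2.2}$$

### 2.3 A finite-sample deviations bound

**Theorem 1.** *There is a universal constant $C_0$ with the following property. Let $\epsilon\in(0,1]$ and $\gamma\in(0,1/2)$, and suppose that*
$$r\ge C_0\,\frac{d\log(2Rn)+\log(1/\gamma)}{\epsilon},\qquad n\ge C_0\log^2(n/\gamma)\big((rd)^{2/3}+r\big). \tag{2.3}$$
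*Then $\tilde\theta_n$ is $\epsilon$-differentially private and is computed in time polynomial in $n$ and the length of the input.*

*Suppose further that the data are drawn independently from $\mathcal N(\theta,\Sigma)\in\mathcal G_d(R)$, after which an adversary replaces at most $r/4$ points. Then, with probability at least $1-\gamma$,*
$$\|\tilde\theta_n-\theta\|_\Sigma\le C\sqrt{r/n}.$$

The proof is in Section 4. Choosing $r$ as small as possible gives the sample complexity. Below, $\widetilde O$ hides powers of $\log(dR/(\alpha\epsilon\gamma))$.

**Corollary 2.** *Mahalanobis error $\alpha\le1$ is attained on $\mathcal G_d(R)$ in polynomial time under $\epsilon$-differential privacy with*
$$n=\widetilde O\Big(\frac{d^{4/3}}{\epsilon^{2/3}}+\frac{d}{\alpha^2\epsilon}\Big).$$

### 2.4 A matching computational lower bound

The *sparse vector problem* $\mathrm{SV}(d,\kappa,N)$ has input $\xi_1,\dots,\xi_N\in\mathbb R^d$. A randomized algorithm solves it if, as $d\to\infty$,

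- it accepts with probability $1-o(1)$ when the $\xi_j$ are independent standard Gaussian vectors;
- it rejects with probability $1-o(1)$ on *every* input for which some unit vector $v$ satisfies $|v\cdot\xi_j|\le d^{-4}$ for all but $\kappa$ indices $j$.

In the second case, the column space of the $N\times d$ data matrix contains a vector with at most $\kappa$ non-negligible entries.

**Theorem 3.** *Fix $\alpha\ge1$. Suppose that an $\epsilon$-differentially private estimator takes $n\le d^2$ points of $\mathbb R^{2d}$ and has Mahalanobis error at most $\alpha$ with probability at least $2/3$ under every law in $\mathcal G_{2d}(d^2)$. Then $\mathrm{SV}(d,\lfloor d/\epsilon\rfloor,N)$ with $N=O(n\log^2d)$ can be solved using $O(\log d)$ calls to the estimator and polynomially many further arithmetic operations and Gaussian draws.*

The proof is in Section 5. For planted sparse vectors, spectral methods succeed when $N\gg(\kappa d)^{2/3}$, and low-degree polynomials fail below that threshold (Mao and Wein, 2021). This motivates the following conjecture.

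**Conjecture SV.** *For every $c>0$ and every $\kappa=\kappa(d)\in[d,d^2]$, no polynomial-time algorithm solves $\mathrm{SV}(d,\kappa,N)$ with $N\le(\kappa d)^{2/3}d^{-c}$.*

The conjecture follows from the hardness of any one planted distribution supported, with high probability, on inputs of the second kind.

**Corollary 4.** *Assume Conjecture SV. Fix $c,\alpha>0$ and let $1/d\le\epsilon\le1$. No polynomial-time $\epsilon$-differentially private estimator has Mahalanobis error at most $\alpha$ with probability $2/3$ throughout $\mathcal G_d(d^2)$ using*
$$n\le d^{4/3-c}\epsilon^{-2/3}.$$

This is immediate from Theorem 3, after appending an independent Gaussian coordinate if the dimension is odd. For $\epsilon<1/d$, the term $d/\epsilon$ dominates Corollary 2 at constant accuracy. That term is necessary unconditionally, by the packing argument of Hardt and Talwar (2010).

### 2.5 An example

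**Example 1 (Comparison with the halfspace median).** Under $\mathcal N(\theta,\Sigma)$, the halfspace depth of $y$ is $\Phi(-\|y-\theta\|_\Sigma)$. Its empirical version is uniformly within $O(\sqrt{d/n})$ of this value with high probability. An ellipsoid of Mahalanobis radius $1/n$ fills a fraction $(Rn)^{-O(d)}$ of $Q$. The exponential mechanism for halfspace depth therefore has error $O(\sqrt{d/n}+d\log(Rn)/(n\epsilon))$ once this quantity is small. For fixed $\alpha$ and $\epsilon$, and $R=d^2$, the sample sizes compare as follows.

| Privacy | Time | Sample size |
|---|---|---|
| Pure | Exponential | $\widetilde O(d)$, halfspace median |
| Approximate, $\delta=d^{-O(1)}$ | Polynomial | $\widetilde O(d)$, earlier work |
| Pure | Polynomial | $\widetilde O(d^2)$, earlier work |
| Pure | Polynomial | $\widetilde O(d^{4/3})$, optimal under Conjecture SV |

**Remark (Scope).** Theorems 1 and 3 are unconditional, while Corollary 4 is conditional. The accuracy guarantee in Theorem 1 is proved only for Gaussian samples. We do not claim that its dependence on small $\alpha$ is optimal or that its running time is practical.

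## 3. A certificate for Gaussian samples

Assume (2.3), so that $d\le r\le n/100$. Let $X$ be the uncontaminated sample, with mean $\bar x$, and set
$$z_i=\Sigma^{-1/2}(x_i-\theta),\qquad Y_i=z_iz_i^\top-I,\qquad G_{ij}=z_i\cdot z_j,\qquad \ell=\log(n/\gamma).$$
Let $F$ be the $n^2\times n^2$ matrix with entries
$$F_{(i_1,i_3),(i_2,i_4)}=\operatorname{tr}(Y_{i_1}Y_{i_2}Y_{i_3}Y_{i_4})\,\mathbf 1\{i_1,i_2,i_3,i_4\text{ distinct}\}.$$

**Lemma 5.** *With probability at least $1-\gamma/2$, all of the following hold.*

1. $\frac n2I\preceq\sum_i(z_i,1)(z_i,1)^\top\preceq2nI$ *and* $\|\bar x-\theta\|_\Sigma\le\frac12\wedge C\sqrt{r/n}$.
2. $G_{ii}\le C\ell d$ *for all $i$, and* $|G_{ij}|\le C\ell\sqrt d$ *for all $i\ne j$.*
3. $\|F\|\le C\ell^4(nd^2+n^2)$.

Items 1 and 2 are standard Gaussian concentration bounds. Item 3 is proved in Appendix A. We call this event $\mathcal E$.

**Proposition 6.** *On $\mathcal E$, we have $f_0(\bar x;X)=0$.*

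*Proof.* Take $w=\mathbf 1$ and $S=S_{\mathbf 1}$, so that $Se=n(\bar x,1)$. It suffices to show that every pseudo-expectation of level $r$ satisfies
$$\tilde{\mathbb E}\sum_i b_i(u\cdot\tilde x_i)^2\le\tfrac12\tilde{\mathbb E}\,u^\top S_{\mathbf 1}u. \tag{3.1}$$
There are linear functions $u'\in\mathbb R^d$ and $u_0\in\mathbb R$ of $u$ such that $u\cdot\tilde x_i=u'\cdot z_i+u_0$ for all $i$. For a polynomial $p(b)$, write $L(p)=\tilde{\mathbb E}[p\,|u'|^2]$, and put $M=L(1)$.

Each monomial in $b$ equals its own square. Hence $L$ is nonnegative on monomials of degree at most four, and $L(s^m)\le r^mM$ for $m\le4$. We use two consequences.

- A sum of monomials indexed by $m$-tuples, with coefficients of absolute value at most $a$, has $|L|\le ar^mM$.
- For a matrix $B$, the polynomials $\|B\||\psi|^2\pm\psi^\top B\psi$ are sums of squares in $\psi$. Taking $\psi=b$ and $\psi=b\otimes b$ gives
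$$|L(b_i\,b^\top Bb)|\le\|B\|L(b_is),\qquad |L((b\otimes b)^\top F(b\otimes b))|\le\|F\|r^2M .$$

Let $A=\sum_i b_iY_i$. We expand $\operatorname{tr}A^4$ over index tuples and group them by their number of distinct values.

*One or two values.* Expanding each $Y_i$ expresses the trace through products of entries of $G$. By item 2, the coefficients are at most $C\ell^4d^4$ for one value and at most $C\ell^4d^3$ for two values. These tuples contribute at most $C\ell^4(rd^4+r^2d^3)M$.

*Three values.* Put $U_i=\sum_{j\ne i}b_jY_j$. Up to further terms with two values, already bounded above, these tuples sum to
$$4\sum_i b_i\operatorname{tr}(Y_i^2U_i^2)+2\sum_i b_i\operatorname{tr}(Y_iU_iY_iU_i).$$
Direct expansion gives
$$\operatorname{tr}(Y_i^2U_i^2)=(G_{ii}-2)|U_iz_i|^2+\operatorname{tr}U_i^2,$$
$$\operatorname{tr}(Y_iU_iY_iU_i)=(z_i^\top U_iz_i)^2-2|U_iz_i|^2+\operatorname{tr}U_i^2 .$$
For any real vector $b$, Cauchy–Schwarz gives $\operatorname{tr}U_i^2\le C\ell^2nd^2|b|^2$. Items 1 and 2 give
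$$|U_iz_i|=\Big|\sum_{j\ne i}b_jG_{ij}z_j-\Big(\sum_{j\ne i}b_j\Big)z_i\Big|\le C\ell\sqrt{nd}\,|b| .$$
Both traces are therefore quadratic forms in $b$ of operator norm at most $C\ell^3nd^2$. These tuples contribute at most $C\ell^3nd^2r^2M$.

*Four values.* These tuples sum to $(b\otimes b)^\top F(b\otimes b)$, which is bounded using item 3.

Since $d\le r\le n$, we conclude from (2.3) that
$$L(\operatorname{tr}A^4)\le C\ell^4r^2(nd^2+n^2)M\le\Lambda^4M,\qquad\text{where }\Lambda=n/100 .$$

The polynomial $|u'|^2\operatorname{tr}A^4-|A^2u'|^2$ is a sum of squares, by Lagrange's identity applied to each row of $A^2$. Also,
$$A^4-4\Lambda^3A+3\Lambda^4I=(A^2-\Lambda^2I)^2+2\Lambda^2(A-\Lambda I)^2 .$$
All the squares involved are of linear forms in $u$ with degree at most two in $b$. It follows that $\tilde{\mathbb E}\,u'^\top Au'\le\Lambda M$, and hence
$$\tilde{\mathbb E}\sum_i b_i(u'\cdot z_i+u_0)^2\le2(\Lambda+r)M+2r\,\tilde{\mathbb E}u_0^2\le\frac n{25}\big(M+\tilde{\mathbb E}u_0^2\big).$$
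By item 1, the right side of (3.1) is at least $\frac n4(M+\tilde{\mathbb E}u_0^2)$. This proves (3.1). ∎

## 4. Proof of Theorem 1

We use three lemmas. The first holds for all datasets. It explains why the level of the pseudo-expectations decreases as $k$ increases.

**Lemma 7.** *The function $f_k(\cdot;X)$ is convex and $n$-Lipschitz. If $X$ and $X'$ are adjacent or equal and $k<r$, then*
$$f_{k+1}(y;X')\le f_k(y;X).$$
*Consequently, $\mathrm{Out}$ has convex sublevel sets and changes by at most one between adjacent datasets.*

*Proof.* The function $V_k$ is a maximum of linear functions of $(w,S)$, and the constraints are convex. This gives convexity. The Lipschitz bound is immediate.

Suppose that the datasets agree outside index $j$, and let $(w,S)$ be feasible for $f_k(y;X)$. Obtain $w'$ from $w$ by setting $w'_j=0$. Then $(w',S)$ is feasible for $f_{k+1}(y;X')$.

Given $\tilde{\mathbb E}$ of level $t=r-k-1$, define $\tilde{\mathbb E}'p=\tilde{\mathbb E}\bar p$, where the bar denotes the substitution $b_j=1$. This functional is normalized and nonnegative on squares. Moreover, for $\deg_bq\le3$,
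$$\tilde{\mathbb E}'(t+1-s)q^2=\tilde{\mathbb E}(t-s)\bar q^{\,2}+\tilde{\mathbb E}(b_j\bar q)^2\ge0 .$$
Thus $\tilde{\mathbb E}'$ has level $r-k$.

The substitution removes the $j$th summand in the definition of $V_k$. The objective for $(w',S,X')$ under $\tilde{\mathbb E}$ therefore equals the objective for $(w,S,X)$ under $\tilde{\mathbb E}'$. Maximizing over $\tilde{\mathbb E}$ proves the inequality. ∎

**Lemma 8.** *On $\mathcal E$, if $k\le r$ and $f_k(y;X)\le r\tau$, then $\|y-\theta\|_\Sigma\le C\sqrt{r/n}$.*

*Proof.* Let $(w,S)$ attain the minimum and put $\Delta=S-S_w$. By (2.1),
$$0\preceq\Delta\preceq S_{\mathbf 1}+2r\tau I .$$
Fix $a$ with $a^\top\Sigma a=1$ and let $u=(a,-a\cdot\theta)$. Then $|u|^2\le2R^4$ and $u\cdot\tilde x_i=a\cdot(x_i-\theta)$. Recalling that $r\tau=1/(8R^4)$, we obtain
$$u^\top\Delta u\le3n,\qquad e^\top\Delta e\le r+1,\qquad |u^\top Se-n\,a\cdot(y-\theta)|\le1 .$$
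Cauchy–Schwarz gives $|u^\top\Delta e|\le\sqrt{3n(r+1)}$. It also gives
$$|u^\top S_we|\le n\|\bar x-\theta\|_\Sigma+\sum_i(1-w_i)|a\cdot(x_i-\theta)|\le n\|\bar x-\theta\|_\Sigma+\sqrt{2nr}.$$
Add these bounds, divide by $n$, and take the supremum over $a$. ∎

Partition $Q$ into $\lceil4R^2n\rceil^d$ congruent cubes, which we call cells. The next lemma is proved in Appendix A.

**Lemma 9.** *There is a polynomial-time $\epsilon$-differentially private algorithm that outputs the center of a cell. For every dataset $X'$ and every union of cells $\mathcal A$, its output lies in $\mathcal A$ with probability at most $1.4\,(\pi_{X'}(\mathcal A)+\gamma/4)$.*

*Proof of Theorem 1.* Let $\tilde\theta_n$ be the output of this algorithm. Only the accuracy claim remains.

Work on $\mathcal E$, let $X'$ be the contaminated dataset, and put $k_1=\lfloor r/4\rfloor$. Proposition 6 and Lemma 7 give $f_{k_1}(\bar x;X')=0$. Hence $\mathrm{Out}(\cdot;X')\le k_1$ on the ball of radius $\tau/n$ about $\bar x$. This ball lies in $Q$. Comparing volumes and using (2.3),
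$$\pi_{X'}(\mathrm{Out}=K)\le e^{-\epsilon(K-k_1)/6}\Big(\frac{4Rn\sqrt d}{\tau}\Big)^d\le\frac\gamma{10}.$$
By Lemma 9, with probability at least $1-\gamma/2$ the chosen cell contains a point $y$ with $\mathrm{Out}(y;X')<K$. For this point, Lemma 7 gives
$$f_{K+k_1}(y;X)\le f_K(y;X')\le r\tau .$$
Lemma 8 now bounds $\|y-\theta\|_\Sigma$. Each cell has Mahalanobis diameter at most $\sqrt d/n$, which completes the proof. ∎

## 5. Optimality of Theorem 1

The reduction has two parts. Privacy forces every accurate output to lie near the hidden hyperplane $v^\perp$, since an accurate output away from it would reveal $d$ numbers that only $\kappa$ observations carry. An estimator with this behavior can then be used to amplify correlation with $v$ until a contradiction appears.

*Proof of Theorem 3.* Throughout, $d$ is sufficiently large in terms of $\alpha$. Set
$$m=\lceil64\log d\rceil,\qquad J=\lceil2\log_2d\rceil,\qquad \sigma=30\alpha d,\qquad N=3Jmn .$$
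Start from a uniformly random unit vector $u\in\mathbb R^d$. Perform $3J$ rounds, each using $n$ fresh blocks of $m$ input vectors. In each round put $\mu=4\alpha u$ and proceed as follows.

1. For a block $\xi_1,\dots,\xi_m$, let $t=(u\cdot\xi_j)_{j\le m}$ and draw $\zeta\sim\mathcal N(4\alpha,1)$. Choose a unit vector $a\in\mathbb R^m$, depending only on $(t,\zeta)$, such that $a\cdot t=\zeta$ whenever $|t|>|\zeta|$. Form $x=\sum_j a_j\xi_j$. The $n$ blocks give $x_1,\dots,x_n$.
2. Draw a $d\times d$ matrix $W$ and vectors $g_1,\dots,g_n$, all with independent standard Gaussian entries. Run the estimator on the points $(x_i,\ \sigma Wx_i+g_i)$, and denote its output by $(p,q)$.
3. Call the round *successful* if $|p-\mu|\le\alpha$ and $|q-\sigma Wp|\le\alpha$. If it is successful and $p\ne\mu$, replace $u$ by $(\mu-p)/|\mu-p|$.

Accept if at least $J$ rounds are successful.

**Gaussian inputs.** Condition on the earlier rounds. The component of $x$ orthogonal to $u$ is standard Gaussian and independent of $(t,\zeta)$, because $a$ is a unit vector determined by $(t,\zeta)$. Gaussian tail bounds give $\Pr(|t|\le|\zeta|)\le3d^{-4}$. Thus $x_1,\dots,x_n$ are within total variation distance $3d^{-2}$ of an independent sample from $\mathcal N(\mu,I)$.

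For such a sample, given $W$, the estimator receives independent points from $\mathcal N(\theta,\Sigma)$, where
$$T=\begin{pmatrix}I&0\\ \sigma W&I\end{pmatrix},\qquad \theta=T\binom\mu0,\qquad \Sigma=TT^\top .$$
With probability $1-o(1)$ we have $\|W\|\le3\sqrt d$. In that case $\|T\|$ and $\|T^{-1}\|$ are at most $1+90\alpha d^{3/2}$, so this law belongs to $\mathcal G_{2d}(d^2)$. Moreover,
$$\|(p,q)-\theta\|_\Sigma^2=|p-\mu|^2+|q-\sigma Wp|^2 .$$
Each round therefore succeeds with conditional probability at least $0.6$, and the test accepts with probability $1-o(1)$.

**Inputs with a sparse direction.** Fix such an input and its unit vector $v$, and let $\kappa=\lfloor d/\epsilon\rfloor$. Call a round *exceptional* if it is successful and $|v\cdot p|>1/d$.

Condition on the earlier rounds and on $x_1,\dots,x_n$. All but $\kappa$ of the indices satisfy $|v\cdot x_i|\le\sqrt m\,d^{-4}$. Call these indices ordinary.

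Write $W=W_0+hv^\top$, where $h=Wv$ is standard Gaussian and independent of $W_0$. The second half of the $i$th data point is
$$\sigma W_0x_i+\sigma(v\cdot x_i)h+g_i .$$
We remove the term containing $h$ in two steps.

First remove it at the ordinary indices. Given $W$, this shifts a standard Gaussian vector by at most $\sigma|h|\sqrt{nm}\,d^{-4}$. Averaging over $W$, the probability of an exceptional round changes by at most
$$30\alpha\sqrt m\,d^{-3/2}.$$
Next remove it at the remaining indices. By privacy, the probability before this step is at most $e^{\epsilon\kappa}\le e^d$ times the probability after it.

Now $(p,q,W_0)$ is independent of $h$. An exceptional round requires
$$|q-\sigma W_0p-\sigma(v\cdot p)h|\le\alpha\qquad\text{and}\qquad|v\cdot p|>1/d .$$
These conditions confine $h$ to a ball of radius $\alpha d/\sigma=1/30$ determined by $(p,q,W_0)$. Such a ball has Gaussian measure at most $30^{-d}$. In the original experiment, a round is therefore exceptional with probability at most
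$$(e/30)^d+30\alpha\sqrt m\,d^{-3/2}.$$
With probability $1-o(1)$, none of the $3J$ rounds is exceptional.

With probability $1-o(1)$, we also have $|v\cdot\mu|\ge2/d$ at the start. While this inequality holds, a successful round that is not exceptional satisfies
$$|v\cdot(\mu-p)|\ge\tfrac12|v\cdot\mu|\qquad\text{and}\qquad|\mu-p|\le\alpha .$$
The update therefore at least doubles $|v\cdot\mu|$. Unsuccessful rounds leave $\mu$ unchanged. After $J$ successes we would have $|v\cdot\mu|\ge2d>4\alpha=|\mu|$, which is impossible. The test thus rejects with probability $1-o(1)$. ∎

### 5.1 Evidence for Conjecture SV

Let $d\le\kappa\le N$ and $\eta=\kappa/(2N)$. Define a planted law $P$ as follows. Draw a uniform unit vector $v$. Given $v$, each $\xi_j$ is independently standard Gaussian on $v^\perp$ and has law $\mathcal N(0,\nu_j)$ along $v$. The variances are independent, with
$$\nu_j=d^{-10}\ \text{ with probability }1-\eta,\qquad \nu_j=\frac{1-(1-\eta)d^{-10}}{\eta}\ \text{ otherwise}.$$
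For $N\le d^2$, a draw from $P$ must be rejected in $\mathrm{SV}(d,\kappa,N)$ with probability $1-o(1)$.

The lattice algorithms of Zadik et al. (2022) and Diakonikolas and Kane (2022) need nearly discrete values along $v$, so they do not apply to this law. The following calculation follows Mao and Wein (2021).

**Proposition 10.** *Let $\varphi$ be a polynomial of degree $D\le d\eta^2/2$ with mean zero and variance one under standard Gaussian inputs. Then*
$$(\mathbb E_P\varphi)^2\le\exp\Big(\frac{32N^3D^2}{\kappa^2d^2}\Big)-1 .$$
*In particular, if $N\le(\kappa d)^{2/3}d^{-c}$, then $\mathbb E_P\varphi=o(1)$ for all such polynomials of degree at most $d^c$.*

*Proof.* Let $a_j$ be the $P$-expectation of the $j$th normalized Hermite polynomial at $v\cdot\xi_1$. The odd coefficients vanish, and $a_2=0$ because $\mathbb E\nu_1=1$. For $j\ge2$,
$$a_{2j}^2=\frac{(2j-1)!!}{(2j)!!}\big(\mathbb E(\nu_1-1)^j\big)^2\le4\eta^{2-2j}.$$
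Let $v'$ be an independent copy of $v$. Hermite orthogonality and Cauchy–Schwarz give
$$1+(\mathbb E_P\varphi)^2\le\sum_{j_1+\dots+j_N\le D}\mathbb E(v\cdot v')^{j_1+\dots+j_N}\prod_i a_{j_i}^2 .$$
For $2t\le D$ we have $\mathbb E(v\cdot v')^{2t}\le(D/d)^t$. The right side is therefore at most
$$\Big(1+4\eta^2\sum_{j\ge2}\Big(\frac D{d\eta^2}\Big)^j\Big)^N\le\exp\Big(\frac{8ND^2}{\eta^2d^2}\Big).$$
This is the first claim. For the second, the assumption on $N$ gives $d\eta^2/2\ge d^{3c}/8$, and the exponent is at most $32d^{-c}$. ∎

## Appendix A. Technical proofs

*Proof of Lemma 5, item 3.* We use the noncommutative Khintchine inequality in the following standard form (Tropp, 2015, Theorem 4.1.1, combined with Gaussian concentration). For fixed $N_1\times N_2$ matrices $B_a$, independent standard Gaussians $g_a$ and $p\ge1$,
$$\Big(\mathbb E\Big\|\sum_a g_aB_a\Big\|^p\Big)^{1/p}\le C\sqrt{p+\log(N_1+N_2)}\,\Big(\Big\|\sum_aB_aB_a^\top\Big\|^{1/2}+\Big\|\sum_aB_a^\top B_a\Big\|^{1/2}\Big).$$
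The two terms on the right are the norms of the matrices obtained by appending $a$ to the column index and to the row index. The idea of iterating this inequality is due to Haagerup and Pisier (1993); see also Bandeira et al. (2025).

Let $g^{(1)},\dots,g^{(8)}$ be independent standard Gaussian $n\times d$ arrays, and realize $z_i=8^{-1/2}\sum_t g_i^{(t)}$. For $t\ne t'$, we have $\mathbb E[g_i^{(t)}g_i^{(t')\top}\mid z]=Y_i/8$. Different rows are conditionally independent. Hence $F=8^4\,\mathbb E[F'\mid z]$, where
$$F'_{(i_1,i_3),(i_2,i_4)}=\mathbf 1\{i_1,\dots,i_4\text{ distinct}\}\sum_{p_1,\dots,p_4\in[d]}\ \prod_{t=1}^4g^{(2t-1)}_{i_tp_t}\,g^{(2t)}_{i_tp_{t+1}}$$
and subscripts are cyclic. By Jensen's inequality, it suffices to bound the moments of $\|F'\|$.

Apply the Khintchine inequality with $p=\ell$ to each of the eight arrays in turn. All dimensions are at most $n^{18}$. Thus $(\mathbb E\|F'\|^\ell)^{1/\ell}$ is at most $C\ell^4$ times the largest norm among $2^8$ deterministic $0/1$ matrices. In each of them, the index pair of every Gaussian factor has been appended to either the row index or the column index.

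Call one of the variables $i_1,\dots,i_4,p_1,\dots,p_4$ *shared* if it occurs in both the row index and the column index. The matrix is block diagonal with respect to the shared variables. Each block has at most one nonzero entry for each assignment of the other variables. Its squared norm is therefore at most $n^4d^4/H$, where $H$ is the product of the ranges of the shared variables.

Each of the four triples $(i_t,p_{t+1},i_{t+1})$ contains a shared variable. Indeed, $i_t$ and $i_{t+1}$ start on opposite sides. If neither is shared, then the pairs $(i_t,p_{t+1})$ and $(i_{t+1},p_{t+1})$ were appended to opposite sides, and so $p_{t+1}$ is shared.

Each $i_t$ belongs to two triples and each $p_t$ to one. Hence $H\ge(\sqrt n\wedge d)^4$, and every one of the matrices has norm at most $nd^2\vee n^2$. Markov's inequality gives item 3 with failure probability at most $e^{-\ell}=\gamma/n$. ∎

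*Proof of Lemma 9.* We use two standard facts.

- A convex function with a polynomial-time approximate evaluation oracle can be minimized over a well-bounded convex body to additive error $\rho$ in time polynomial in the input length and $\log(1/\rho)$ (Grötschel, Lovász and Schrijver, 1988).
- Given a convex body with a weak membership oracle and known inner and outer balls, one can sample from it to total variation error $\rho$, and estimate its volume within a factor $e^{\pm\beta/2}$ with failure probability $\rho$. The time is polynomial in the input length, $1/\beta$ and $\log(1/\rho)$ (Dyer, Frieze and Kannan, 1991; Kannan, Lovász and Simonovits, 1997).

The pseudo-expectations of a given level form a spectrahedron of polynomial size, whose moment coordinates are bounded by one. At every level that is at least five, it has an explicit interior point: take $b$ uniform among vectors with at most four ones, and $u$ independent and uniform on the sphere. Thus $V_k$ can be evaluated to any precision for $k\le K$. By (2.1), the minimization defining $f_k$ can be restricted to matrices of polynomial bit size. Hence $f_k$ can also be evaluated to any precision for $1\le k\le K$.

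Put $\beta=\epsilon/6$. Let $Q_k=\{y\in Q:f_k(y)\le k\tau\}$ for $1\le k<K$, and let $Q_K=Q$. These sets are convex and nested, and
$$e^{-\beta\,\mathrm{Out}}=\sum_{k=1}^Kc_k\mathbf 1_{Q_k},\qquad c_k=e^{-\beta k}-e^{-\beta(k+1)}\ \ (k<K),\qquad c_K=e^{-\beta K}.$$

For each $k<K$, find a point $y_k\in Q$ that minimizes $f_k$ to within $\tau/8$, and evaluate $f_k(y_k)$ to within $\tau/8$. Let $k^*$ be the first index at which the computed value is at most $(k-\frac12)\tau$, with $k^*=K$ if there is none.

If $k^*<K$, every $Q_k$ with $k\ge k^*$ contains the part of $Q$ within distance $\tau/(4n)$ of $y_{k^*}$. These sets therefore have known inner balls and weak membership oracles. For $k<k^*$, we have $\min_Qf_k>(k-1)\tau$, so $\mathrm{Out}\ge k^*-1$ everywhere. Discarding the terms with $k<k^*$ thus changes the normalized density by a factor within $e^{\pm\beta}$.

Choose $k\ge k^*$ with probability proportional to $c_k$ times the estimated volume of $Q_k$. Sample from $Q_k$ and record the cell. The probability of each cell is within a factor $e^{\pm2\beta}$ of its $\pi_{X'}$-probability, up to an additive error $(K+1)\rho$.

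Let $\mathcal M$ be the number of cells, and choose $\rho$ so that $(K+1)\rho\le\beta\gamma/(8\mathcal M)$. Then $\log(1/\rho)$ is polynomial. Finally, with probability $\gamma/4$, replace the recorded cell by a uniformly random cell.

The uniform component absorbs the additive error. The output law is therefore pointwise within $e^{\pm2\beta}$ of
$$(1-\gamma/4)\,\pi_{X'}+(\gamma/4)\,\mathrm{Unif}$$
on the cells. This mixture is $2\beta$-differentially private by Lemma 7, so the algorithm is $6\beta=\epsilon$-differentially private. The probability bound follows from $e^{2\beta}\le1.4$. ∎
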